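\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\Wb}{\mathsf{Wb}}
\newcommand{\SLE}{\mathrm{SLE}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title[Conformal invariance of optimal matching]{Conformal invariance of the planar optimal matching with free and wired boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

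\begin{document}
\begin{abstract}
When one point is added or moved, the quadratic optimal matching of two uniform random point clouds changes along an alternating path. We prove that in the plane this path has a conformally invariant scaling limit. If points may be matched to the boundary, the limit is radial $\SLE_2$. For the usual matching it is a path in the continuum uniform spanning tree with free boundary conditions.

The proof rests on an exact identity, valid in all dimensions $d\ge2$ and for any number of points: given a dual potential, the alternating paths form a weighted random spanning tree on the cells of a Laguerre diagram.
\end{abstract}
\maketitle

\section{Introduction}
This article shows that the random optimal matching problem in the plane has a conformally invariant scaling limit, described by the Schramm--Loewner evolution $\SLE_2$. A connection between the two was recently put forward by Caracciolo, Sicuro and Sportiello \cite{CSS}.
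\medskip

Let $\Lambda\subset\R^d$ be a bounded domain and let $X,Y\subset\Lambda$ be finite. A matching is a set $M$ of disjoint pairs $(x,y)\in X\times Y$. In the usual problem $|X|=|Y|$, and one minimizes
\begin{align}\label{eq:free}
\sum_{(x,y)\in M}|x-y|^2
\end{align}
over perfect matchings. In the boundary problem one minimizes
\begin{align}\label{eq:wired}
\sum_{(x,y)\in M}|x-y|^2+\sum_{w\in X\cup Y\text{ unmatched}}\dist(w,\partial\Lambda)^2
\end{align}
over all matchings. The minima are the Wasserstein cost $\W_2^2$ and the boundary transport cost $\Wb^2_\Lambda$ of \cite{FG} between the counting measures. We call \eqref{eq:free} the \emph{free} and \eqref{eq:wired} the \emph{wired} problem.

For random points the two problems agree to leading order. In the plane this is shown in \cite{AGT}. For the transport to the Lebesgue measure in $d\ge3$ it is shown in \cite{GHT}, and Huesmann and Wachtel \cite{HW} proved that the optimizers then have the same stationary limit as well. We study a finer object, which does feel the boundary condition: the response of the optimizer to a change of a single point.
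\medskip

Let $X_1,Y_1,X_2,Y_2,\dots$ be independent and uniform in $\Lambda$, and let $X=\{X_1,\dots,X_n\}$. If we add a point $z$ to $\{Y_1,\dots,Y_n\}$ in the wired problem, it takes away the partner of another point. That point takes the partner of a third one, and so on, until the boundary absorbs the excess. The symmetric difference of the two optimal matchings is thus an alternating path $\gamma_n^z$. We view it as a polygonal curve which ends at $z$.

\begin{theorem}\label{T:wired}
Let $\Lambda\subset\R^2$ be a bounded simply connected domain and $z\in\Lambda$. As $n\to\infty$, the curve $\gamma_n^z$ converges in law, uniformly up to reparametrization, to radial $\SLE_2$ in $\Lambda$, aimed at $z$ and started from harmonic measure. For distinct $z_1,\dots,z_k\in\Lambda$, the curves $\gamma_n^{z_1},\dots,\gamma_n^{z_k}$ converge jointly to the corresponding branches of the wired continuum uniform spanning tree.\footnote{The limit objects are defined in Subsection \ref{SS:SLE}.}
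\end{theorem}

No regularity of $\partial\Lambda$ is needed. By \cite{Bef} the limit curve has dimension $5/4$.

In the free problem we move a point instead of adding one. For $a\neq b$ in $\Lambda$, the optimal perfect matchings of $X$ with $\{Y_1,\dots,Y_{n-1},a\}$ and with $\{Y_1,\dots,Y_{n-1},b\}$ differ along an alternating path $\gamma_n^{a,b}$ from $a$ to $b$.

\begin{theorem}\label{T:free}
Let $\Lambda\subset\R^2$ be a bounded convex domain. As $n\to\infty$, the path $\gamma_n^{a,b}$ converges in law, in the Hausdorff distance, to the path $\Gamma_\Lambda^{a,b}$ between $a$ and $b$ in the free continuum uniform spanning tree. If $\varphi$ maps $\Lambda$ conformally onto a bounded convex domain $\Lambda'$, then $\varphi(\Gamma_\Lambda^{a,b})$ has the law of $\Gamma_{\Lambda'}^{\varphi(a),\varphi(b)}$.
\end{theorem}

The two boundary conditions therefore lead to limits which are planar duals of each other. Both theorems come from an exact description of the alternating paths at finite $n$. We state it here for the free problem; Proposition \ref{P:law} also covers the wired one.

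\begin{theorem}\label{T:exact}
Let $d\ge2$, let $X\subset\Lambda$ be any set of $n\ge2$ points, and let $Y_1,\dots,Y_{n-1}$ be independent and uniform in $\Lambda$. Let $C_x$ be the optimal cost of matching these points with $X\setminus\{x\}$, and set
\[
V_x=\{y\in\R^d:\ |y-x|^2+C_x\le|y-x'|^2+C_{x'}\text{ for all }x'\in X\}.
\]
Almost surely each $Y_j$ lies in exactly two cells $V_x,V_{x'}$, and these $n-1$ pairs $\{x,x'\}$ form a spanning tree $\mathcal T$ of $X$. Conditionally on the cells,
\begin{align}\label{eq:ust}
\P\big(\mathcal T=T\,\big|\,(V_x)_{x\in X}\big)\ \propto\prod_{\{x,x'\}\in T}\frac{\Ha^{d-1}(V_x\cap V_{x'}\cap\Lambda)}{|x-x'|}.
\end{align}
The alternating path between $a$ and $b$ follows the path in $\mathcal T$ from the cell of $a$ to the cell of $b$.
\end{theorem}

In other words, alternating paths are exactly loop-erased random walks in a random environment. The face $V_x\cap V_{x'}$ is orthogonal to $x-x'$, and this forces the walk to be close to Brownian motion as soon as the cells are small. We need no information on their shapes or correlations.

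\begin{remark}
Our proof of the scaling limit uses that the cost is quadratic and the density is constant. Other exponents remain open. Theorem \ref{T:wired} also suggests that about $n^{5/8}$ points change their partner, which we do not prove.
\end{remark}

\subsection{Related literature}
Work on the planar problem has focused on the cost \cite{AKT,CLPS,AST,AGT}, whose mean is now known up to $o(1)$ by \cite{Xu}, and on averages of the displacement, which have Gaussian limits \cite{GH}. To our knowledge no scaling limit was known for the alternating paths.

That unions of optimal matchings form spanning trees is due to \cite{CSS}. The cells $V_x$ appear in the work of Xu \cite{Xu}, who shows that their volume fractions are uniform on the simplex. The new part of Theorem \ref{T:exact} is the conditional law \eqref{eq:ust}. A change of variables to a dual potential and a tree was used by Mordant \cite{Mor} for the assignment problem with independent costs. The weights in \eqref{eq:ust} are known from the Hessian of semidiscrete transport \cite{KMT}, and Feng \cite{Fen} used the associated walk to study fluctuations of the cost in $d\ge5$.

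The scaling limits of loop-erased walk and of the uniform spanning tree on the lattice are due to Schramm \cite{Sch} and Lawler, Schramm and Werner \cite{LSW}. Yadin and Yehudayoff \cite{YY} extended the former to planar graphs with an invariance principle. Walks and harmonic functions on orthogonal tilings are studied in \cite{GJN,BG}. Sections \ref{S:walk} and \ref{S:lerw} adapt these results. We give proofs because our graphs change with $n$ and have to be controlled up to a rough boundary.

\section{Preliminaries}
This section collects what we need on dual potentials, random forests and the continuum objects.

\subsection{Potentials and Laguerre cells}\label{SS:cells}
Fix a finite set $X\subset\Lambda$, whose elements we call sites. Let $\hat X=X$ in the free case and $\hat X=X\cup\{\partial\}$ in the wired case, where $\partial$ serves as the partner of all unmatched points of $Y$. Put
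\[
c_x(y)=|y-x|^2,\qquad c_\partial(y)=\dist(y,\Lambda^c)^2 .
\]
A \emph{potential} is a vector $\psi\in\R^X$. In the wired case we require $\psi_x\ge-c_\partial(x)$ and set $\psi_\partial=0$. The cells of $\psi$ are
\[
V_x=\{y\in\R^d:\ c_x(y)+\psi_x\le c_{x'}(y)+\psi_{x'}\text{ for all }x'\in\hat X\},\qquad x\in\hat X .
\]
Every admissible matching of $X$ and $Y$ costs at least
\begin{align}\label{eq:dual}
\sum_{y\in Y}\min_{x\in\hat X}\big(c_x(y)+\psi_x\big)-\sum_{x\in X}\psi_x .
\end{align}
By linear programming duality, a matching is optimal if and only if it attains \eqref{eq:dual} for some potential. This means that
\begin{align}\label{eq:slack}
\begin{gathered}
\text{every $y\in Y$ lies in the cell of its partner,}\\
\text{and $\psi_x=-c_\partial(x)$ for every unmatched site $x$.}
\end{gathered}
\end{align}

Let $p(y)$ be a point of $\Lambda^c$ closest to $y$. For sites $x\ne x'$ we have, almost everywhere,
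\[
|\nabla c_x-\nabla c_{x'}|=2|x-x'|>0,\qquad|\nabla c_x-\nabla c_\partial|=2|x-p(\cdot)|>0 .
\]
Hence the level sets of $c_x-c_{x'}$ are Lebesgue null for all $x\neq x'$ in $\hat X$. In particular two matchings which give different partners to a uniform random point almost surely have different costs. So the optimizers in Theorems \ref{T:wired} and \ref{T:free} are unique. For $x\in X$ and $x'\in\hat X\setminus\{x\}$ define the conductance
\begin{align}\label{eq:kappa}
\kappa(x,x')=\int_{V_x\cap V_{x'}\cap\Lambda}\frac{2\,d\Ha^{d-1}}{|\nabla c_x-\nabla c_{x'}|}.
\end{align}
For two sites this is the weight in \eqref{eq:ust}.

It is useful to resolve $\partial$ into points. Let $\Xi=X$ in the free case. In the wired case let $\Xi=X\cup\Lambda^c$, with $\psi=0$ on $\Lambda^c$. We call $(y,\xi)$ a \emph{tight pair} if $\xi$ minimizes $|y-\xi|^2+\psi_\xi$ over $\Xi$. The set of tight pairs is monotone, that is, any two of them satisfy
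\begin{align}\label{eq:mono}
(y-y')\cdot(\xi-\xi')\ge0 .
\end{align}
The cell of a site $x$ is an intersection of half-spaces. We call it \emph{regular} if it has nonempty interior and $\Ha^{d-1}$-almost every $y\in\partial V_x$ is tight with exactly one point $\xi_x(y)\neq x$. The vector $\xi_x(y)-x$ is then an outer normal of $V_x$ at $y$.

\begin{lemma}\label{L:regular}
Fix all coordinates of $\psi$ except $\psi_x$. For almost every $\psi_x$ the cell $V_x$ is empty or regular.
\end{lemma}
{\sc Proof.}
We have $V_x=\{G\ge\psi_x\}$ for the concave function $G(y)=\min_{\xi\ne x}(|y-\xi|^2+\psi_\xi)-|y-x|^2$. This set is empty or has nonempty interior unless $\psi_x=\max G$. By the coarea formula, for almost every level $G$ is differentiable at $\Ha^{d-1}$-almost every point of the level set. At such a point every minimizer $\xi$ satisfies $\nabla G=2(x-\xi)$, so it is unique.
\qed

\subsection{Random forests}\label{SS:Wilson}
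Consider a Markov chain on a finite set $U$, which jumps with probabilities proportional to rates $\kappa(v,v')$ and is killed when it leaves $U$. Assume that it is killed almost surely from every state. A \emph{forest} is a map $\pi$ on $U$ whose iterates eventually leave $U$ from every starting point. The \emph{branch} of $v$ is the path $v,\pi(v),\pi^2(v),\dots$.

Wilson's algorithm \cite{Wil}, \cite[Chapter 4]{LP} samples $\pi$ with probability proportional to $\prod_{v\in U}\kappa(v,\pi(v))$. One goes through the states in any order, runs the chain from the current state until it is killed or hits an earlier branch, and erases its loops chronologically.

\subsection{Curves and the continuum tree}\label{SS:SLE}
We identify $\R^2$ with $\mathbb C$ and write $B(v,r)$ for discs and $\D=B(0,1)$. Curves are compared in the uniform distance up to reparametrization. A \emph{slit} in a bounded simply connected domain $D$ is a simple curve which starts on $\partial D$ and afterwards stays in $D$. Its other endpoint is the tip.

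We recall some facts from Loewner's theory, see \cite{Law,Pom}. Let $\gamma$ be a slit with tip $z$. Before $\gamma$ reaches $z$, let $g_t:D\setminus\gamma[0,t]\to\D$ be conformal with $g_t(z)=0$ and $g_t'(z)>0$. Write $g_t'(z)=e^{\tau(t)}g_0'(z)$. Then $\tau$ increases continuously and strictly to $\infty$. For $t>0$, $g_t(w)$ has a limit $e^{iW_t}$ as $w\to\gamma(t)$. The function $W$ can be chosen continuous up to $t=0$, and $(\tau,W)$ determines $\gamma$. A random slit has the law $\SLE_2(D,z)$ of radial $\SLE_2$ started from harmonic measure if
\[
W_t=W_0+\sqrt2\,\mathsf B_{\tau(t)},
\]
where $e^{iW_0}$ is uniform and $\mathsf B$ is an independent real Brownian motion. This law is conformally invariant by definition. The curve almost surely avoids any given point other than $z$.

Let $z_1,z_2,\ldots\in\Lambda$ be distinct and $D_0=\Lambda$. Successively sample a slit with law $\SLE_2(D_{k-1},z_k)$ and remove it to obtain $D_k$. The union of these curves contains a unique slit $\beta_k$ in $\Lambda$ with tip $z_k$. The $\beta_k$ are the branches of the \emph{wired continuum uniform spanning tree}.

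The free tree is its planar dual \cite{Sch}, and we describe its paths as branch cuts. Let $\Lambda$ be convex and let $(z_k)$ be dense in $\Lambda\setminus\{a,b\}$. On the dense set $\partial\Lambda\cup\bigcup_k\beta_k$ define
\begin{align}\label{eq:theta}
\theta(u)=\arg\frac{u-a}{u-b}
\end{align}
by taking the principal value on $\partial\Lambda$ and continuing it along each $\beta_k$. Then
\begin{align}\label{eq:Gamma}
\Gamma_\Lambda^{a,b}:=\{x\in\overline\Lambda:\ \theta\text{ has no limit at }x\}.
\end{align}
The proof of Theorem \ref{T:free} shows that the law of this set does not depend on $(z_k)$. It applies equally to a grid of square cells, so \eqref{eq:Gamma} is also the scaling limit of the path in the uniform spanning tree of the grid.

Finally, we say that a curve \emph{encircles} a disc if its trace contains a closed curve which avoids the disc and winds around it. Fix a curve which goes around its starting point and then crosses itself transversally. By the support theorem, scaling and Blumenthal's law, planar Brownian motion $Z$ shadows this curve at arbitrarily small scales. Thus, for every $t>0$, almost surely
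\begin{align}\label{eq:loop}
\text{for some $\varepsilon>0$, every curve $\varepsilon$-close to $Z[0,t]$ encircles $B(Z_0,\varepsilon)$.}
\end{align}

\section{Proof of Theorem \ref{T:exact}}
We treat both boundary conditions together. The sites are fixed and $Y_1,\dots,Y_m$ are independent and uniform in $\Lambda\subset\R^d$. In the wired case $m$ is arbitrary. In the free case $m=n-1$, and we fix a site $x_*$. A \emph{certificate} $(S,\psi,\pi,\iota)$ consists of the following, where $U:=X\setminus S$.
\begin{itemize}
\item A set $S\subset X$ and a potential $\psi$. In the wired case $\psi_x=-c_\partial(x)$ for $x\in S$. In the free case $S=\{x_*\}$ and $\psi_{x_*}=0$.
\item A forest $\pi:U\to\hat X$.
\item An injection $\iota:U\to\{1,\dots,m\}$ such that $Y_{\iota(x)}\in V_x\cap V_{\pi(x)}$ for $x\in U$, and all remaining $Y_j$ lie in $V_\partial$.
\end{itemize}
The last condition gives
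\begin{align}\label{eq:rec}
\psi_x-\psi_{\pi(x)}=(c_{\pi(x)}-c_x)(Y_{\iota(x)}),\qquad x\in U .
\end{align}

\begin{proposition}\label{P:law}
Almost surely there is exactly one certificate. Given $S$, the vector $(\psi_x)_{x\in U}$ has a density. Given $(S,\psi)$, the law of $\pi$ is proportional to $\prod_{x\in U}\kappa(x,\pi(x))$. Given also $\pi$, each $Y_{\iota(x)}$ has a density with respect to $\Ha^{d-1}$ on $V_x\cap V_{\pi(x)}$.
\end{proposition}
{\sc Proof.}
\emph{Existence.} Take the optimal matching of $Y_1,\dots,Y_m$ with $X$ in the wired case, and with $X\setminus\{x_*\}$ in the free case. Let $S$ be the set of sites it does not use, and let $Y_{\iota(x)}$ be the partner of $x\in U$. Let $P$ be the set of potentials which take the prescribed values on $S$ and place every $Y_j$ in the cell of its partner. By \eqref{eq:slack} it is nonempty. In the free case we use here a potential for $X\setminus\{x_*\}$, lowered by a large constant.

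Apart from the values on $S$, the set $P$ is defined by lower bounds on single coordinates and by the inequalities
\begin{align}\label{eq:ineq}
\psi_x-\psi_{x'}\le(c_{x'}-c_x)(Y_{\iota(x)}),\qquad x\in U,\ x'\in\hat X\setminus\{x\}.
\end{align}
It is closed and bounded above, so some $\psi\in P$ maximizes $\sum_x\psi_x$. Draw an arrow from $x$ to $x'$ if \eqref{eq:ineq} is an equality. Suppose that from some sites no chain of arrows leads out of $U$. Then we could increase $\psi$ by a small constant on all these sites and remain in $P$, a contradiction. So we may let $\pi(x)$ be the first step of a shortest chain from $x$ out of $U$. This gives a certificate.

\emph{Uniqueness.} By \eqref{eq:slack} the matching of any certificate is optimal, so $S$ and $\iota$ are almost surely unique. Summing \eqref{eq:rec} and \eqref{eq:ineq} along branches shows that $\psi$ is the greatest element of $P$, so it is unique too. Suppose that two certificates have $\pi(x)\ne\pi'(x)$. Compute $\psi_x$ from \eqref{eq:rec} along the two branches of $x$. Neither returns to $x$, so $(c_{\pi(x)}-c_{\pi'(x)})(Y_{\iota(x)})$ equals a function of the other points. For each of the finitely many choices of $S,\iota,\pi,\pi'$ this has probability zero.

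\emph{The law.} Fix $(S,\pi,\iota)$ and define $\psi$ from the points by \eqref{eq:rec}. Denote the right-hand side of \eqref{eq:rec} by $t_x$. By the coarea formula, the Lebesgue measure in the variable $Y_{\iota(x)}$ disintegrates as
\[
dt_x\,\frac{d\Ha^{d-1}}{|\nabla c_x-\nabla c_{\pi(x)}|},
\]
with the second factor supported on $\{c_{\pi(x)}-c_x=t_x\}$. Since $\pi$ is a forest, the affine map $(\psi_x)_{x\in U}\mapsto(t_x)_{x\in U}$ is triangular with determinant one. Once $\psi$ is fixed, the requirements on a certificate constrain each point separately: $Y_{\iota(x)}$ to $V_x\cap V_{\pi(x)}$, and the others to $V_\partial$. Hence the probability that the certificate has the data $(S,\pi,\iota)$ and a potential in $d\psi$ is
\begin{align}\label{eq:density}
|\Lambda|^{-m}\,2^{-|U|}\,|V_\partial\cap\Lambda|^{m-|U|}\prod_{x\in U}\kappa(x,\pi(x))\prod_{x\in U}d\psi_x .
\end{align}
The factor with $V_\partial$ is absent in the free case. Only the product of conductances depends on $\pi$, and nothing depends on $\iota$. All claims follow.
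\qed
\medskip

By Lemma \ref{L:regular}, the cells $V_x$ with $x\in U$ are almost surely regular. In the free case so is $V_{x_*}$, because adding a constant to $\psi$ does not change the cells.

\begin{lemma}\label{L:path}
Add a point $z\in V_{x_0}$, where $x_0\in\hat X$. Let $x_{i+1}=\pi(x_i)$ until $x_k\notin U$. Match $z$ with $x_0$, match $Y_{\iota(x_i)}$ with $x_{i+1}$ for $i<k$, and keep all other partners. The resulting matching is optimal.
\end{lemma}
{\sc Proof.}
The matching is admissible and satisfies \eqref{eq:slack} with the same $\psi$.
\qed
\medskip

{\sc Proof of Theorem \ref{T:exact}.}
The pairs $\{x,\pi(x)\}$ form a spanning tree $\mathcal T$, and each edge carries one point $Y_j$. For a site $x$, match the point of each edge with the endpoint farther from $x$ in $\mathcal T$. This matching omits $x$, and it is optimal for $X\setminus\{x\}$ by \eqref{eq:slack}. By \eqref{eq:dual}, $C_x-\psi_x$ does not depend on $x$. So the cells in the theorem are those of $\psi$, and \eqref{eq:ust} follows from Proposition \ref{P:law}. By regularity and the last claim of that proposition, no $Y_j$ lies in a third cell.

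Since $\psi$ has a density, $a$ and $b$ almost surely lie in one cell each, say $V_x$ and $V_{x'}$. The optimizers then match $a$ with $x$, respectively $b$ with $x'$. The matchings omitting $x$ and $x'$ differ exactly on the path in $\mathcal T$ between these sites.
\qed

\section{Random walk on orthogonal networks}\label{S:walk}
From now on $d=2$. The following notion covers both the walk on Laguerre cells and its planar dual. An \emph{orthogonal network of mesh $h$} consists of a finite set $U\subset\R^2$, compact convex sets $(V_v)_{v\in U}$ with nonempty disjoint interiors, and measurable maps
\[
\xi_v(y)=v+\ell_v(y)\nu_v(y),\qquad\inf\ell_v>0,
\]
defined for $\Ha^1$-almost every $y\in\partial V_v$. Here $\nu_v$ is the outer unit normal. We require:
\begin{itemize}
\item[(N1)] If $\xi_v(y)=v'\in U$, then $y\in\partial V_{v'}$ and $\xi_{v'}(y)=v$.
\item[(N2)] The pairs $(y,v)$ with $y\in V_v$ and the pairs $(y,\xi_v(y))$ together form a monotone set.
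\item[(N3)] The two entries of each such pair are at distance at most $h$.
\end{itemize}
From $v$, the walk picks $y\in\partial V_v$ with density proportional to $1/\ell_v$ and jumps to $\xi_v(y)$. It is killed when it lands outside $U$. Since $\int_{\partial V_v}\nu_v\,d\Ha^1=0$, it is a martingale. Its steps are bounded below, so it is killed almost surely.

Give a step from $v$ the duration $\frac12\E|\xi_v-v|^2$ and interpolate linearly. After the last jump, continue with an independent Brownian motion. We call the resulting process $Z$ the \emph{extended walk}.

\begin{proposition}\label{P:BM}
Along any sequence of orthogonal networks with mesh tending to zero and starting points tending to $v$, the extended walk converges in law, locally uniformly, to planar Brownian motion from $v$.
\end{proposition}

The main point is that harmonic polynomials of degree two are almost martingales. The energy estimate below is the classical one for finite volume schemes \cite{EGH}.

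\begin{lemma}\label{L:corrector}
Let $U\subset B(0,R)$ and $h\le1$, and let $q(y)=\re y^2$ or $q(y)=\im y^2$. Let $u$ vanish outside $U$ and be such that $q+u$ is harmonic for the walk on $U$. Then $\max|u|\le C_R\sqrt h$.
\end{lemma}
{\sc Proof.}
Let $\sigma$ be the measure on pairs $(v,y)$ given by $\Ha^1$ on $\partial V_v$, with weight $\frac12$ where $\xi_v(y)\in U$. We first show\footnote{In this proof $\lesssim$ hides constants which depend only on $R$. In Section \ref{S:main} they depend only on $\Lambda$.}
\begin{align}\label{eq:area}
\int\ell\,d\sigma\lesssim1 .
\end{align}
Consider a generic line parallel to a coordinate vector $e$. To each crossing $y$ of some $\partial V_v$ attach the interval between $v\cdot e$ and $\xi_v(y)\cdot e$, which has length $\ell|\nu\cdot e|$. By (N2), intervals attached to different $y$ do not overlap, and each $y$ occurs at most twice. So their total length is $\lesssim1$. Integrating over the lines gives $\int\ell(\nu\cdot e)^2d\sigma\lesssim1$. The sum over both directions is \eqref{eq:area}.

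Write $\delta u=u(\xi_v(y))-u(v)$. Since $q$ is quadratic, $\delta q/\ell=\nabla q(\frac{v+\xi_v}2)\cdot\nu_v$. Moreover $\int_{\partial V_v}\nabla q\cdot\nu_v\,d\Ha^1=0$. The equation for $u$ therefore reads
\[
\int_{\partial V_v}\Big(\frac{\delta u}{\ell}+A\Big)d\Ha^1=0,\qquad A:=\Big(\nabla q\big(\tfrac{v+\xi_v(y)}2\big)-\nabla q(y)\Big)\cdot\nu_v(y).
\]
By (N3), $|A|\le2h$. By (N1), the integrand changes sign when a face between two states is seen from the other side. Multiplying by $u(v)$ and summing over $v$ gives $\int|\delta u|^2\ell^{-1}d\sigma=-\int A\,\delta u\,d\sigma$. For $I:=\int|\delta u|\,d\sigma$ we get
\[
I^2\le\int\ell\,d\sigma\int\frac{|\delta u|^2}{\ell}d\sigma\lesssim hI,
\]
so $I\lesssim h$.

The compactly supported function $\sum_vu(v)1_{V_v}$ has total variation at most $I$. Hence each horizontal or vertical strip of width $\sqrt h$ contains a line along which its variation is $\lesssim\sqrt h$. We may assume that the line is not a supporting line of any cell. Then $|u(v)|\lesssim\sqrt h$ whenever $V_v$ meets the line.

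These lines cut the plane into rectangles with sides at most $2\sqrt h$. Start the walk anywhere, and stop it when it is killed or its cell meets a line. Consecutive cells touch, so up to this time it moves by $\lesssim\sqrt h$. Optional stopping for $q+u$ proves the claim.
\qed
\medskip

{\sc Proof of Proposition \ref{P:BM}.}
Replacing $U$ by $U\cap B(0,R)$ gives another orthogonal network and does not change $Z$ before it leaves $B(0,R)$. We may thus assume $U\subset B(0,R)$. At the step times, and at all times after killing,
\[
Z_t,\qquad|Z_t|^2-2t,\qquad q(Z_t)+u(Z_t)1_{\{\text{not killed}\}}
\]
are martingales. The steps have size at most $2h$ and duration at most $2h^2$. By the Burkholder--Davis--Gundy inequality, the processes are tight and have locally bounded fourth moments. By Lemma \ref{L:corrector}, in every limit $Z_t$, $|Z_t|^2-2t$ and $Z_t^2$ are continuous martingales. L\'evy's characterization concludes the proof.
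\qed

\begin{corollary}\label{C:circle}
There are $K\ge2$ and $c>0$ with the following property. In any orthogonal network of mesh $h$ and for any $r\ge Kh$, the extended walk from $v\in U$ encircles $B(v,r)$ before leaving $B(v,4r)$ with probability at least $c$.
\end{corollary}
{\sc Proof.}
Rescale to $v=0$ and $r=1$. The event contains an open set of paths of positive Wiener measure. A sequence of counterexamples with $K\to\infty$ and $c\to0$ would contradict Proposition \ref{P:BM}.
\qed

\section{Loop-erased walks}\label{S:lerw}
Let $D$ be a bounded simply connected domain. Consider Markov chains on finite sets $U_n\subset\R^2$ which are killed almost surely. An edge is a segment between two states with positive transition probability. We say that the chains \emph{approximate} $D$ if the following hold.
\begin{itemize}
\item[(A1)] Edges meet only at common endpoints, and their maximal length tends to zero.
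\item[(A2)] $U_n\to\overline D$ in the Hausdorff distance.
\item[(A3)] If $v_n\in U_n$ and $v_n\to v\in\overline D$, then the trajectory from $v_n$, up to its last state in $U_n$, converges in law as a curve to Brownian motion from $v$ stopped on $\partial D$.
\end{itemize}
We now orient each branch of the associated forest from its last state in $U_n$ towards its starting point.

\begin{proposition}\label{P:LERW}
Assume that the chains approximate $D$. Then the branches of states converging to distinct points $z_1,\dots,z_k\in D$ converge jointly in law to the branches $\beta_1,\dots,\beta_k$ of the wired continuum tree in $D$.
\end{proposition}

This is a version of the theorem of \cite{YY}. We use the quasi-loop argument of \cite{Sch} and the martingale of \cite{LSW}. Until the last step we consider the branch $\gamma_n$ of a single state $z_n\to z\in D$.

\begin{lemma}\label{L:hit}
\begin{enumerate}
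\item Let $F\subset D$ be compact and $r,\delta>0$. There is $\varepsilon>0$ such that the following holds for large $n$. If a path of edges has diameter at least $r$ and passes within $\varepsilon$ of a state $v\in F$, then the chain from $v$ hits it before leaving $B(v,r)$ with probability at least $1-\delta$.
\item If paths of edges $\eta_n$ converge to a slit $\eta$, then the chains killed also on $\eta_n$ approximate $D\setminus\eta$.
\end{enumerate}
\end{lemma}
{\sc Proof.}
By (A3), \eqref{eq:loop} and compactness, for small $\varepsilon$ the chain encircles $B(v,2\varepsilon)$ before leaving $B(v,r/3)$ with probability at least $1-\delta$. It then meets the path, and by (A1) it does so in a state.

For the second claim only (A3) needs proof. Couple the trajectories so that they converge almost surely. In the limit the chain cannot hit $\eta_n$ before the Brownian motion hits $\eta$. If the latter happens inside $D$, then \eqref{eq:loop} at the hitting time shows that the chain hits $\eta_n$ no later.
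\qed

\subsection{Tightness}
\begin{lemma}\label{L:tight}
The curves $\gamma_n$ are tight, and every subsequential limit is almost surely a slit with tip $z$.
\end{lemma}
{\sc Proof.}
In this proof we follow $\gamma_n$ in the direction of the chain. Fix $r>0$. Call two of its states $u,v$, in this order, a quasi-loop if $|u-v|\le\varepsilon$ and the part of $\gamma_n$ between them has diameter larger than $r$. We claim that
\begin{align}\label{eq:quasi}
\lim_{\varepsilon\to0}\limsup_{n\to\infty}\P(\gamma_n\text{ has a quasi-loop})=0 .
\end{align}
By (A3) and compactness, once the chain is within a small distance $\rho$ of $\partial D$, the rest of its trajectory has diameter at most $r$ with high probability. The same then holds for $\gamma_n$. By a covering argument it thus suffices to treat $u,v$ in a fixed disc $B=B(o,s)$, where $4s<r$ and $B'=B(o,2s)$ has its closure in $D$.

Let $t_1<t_2<\dots$ be the successive entrance times into $B$, separated by exits from $B'$. Their number is tight by (A3). Let $L_j$ be the loop-erasure of the trajectory up to time $t_j$. It has at most $j$ maximal subpaths in $B'$ which meet $B$.

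Suppose that $u,v\in B$ form a quasi-loop, and pick a state $w\notin B'$ of $\gamma_n$ between them. After its last visit to $w$, the chain never hits the part of $\gamma_n$ up to $w$. Let $t_j$ be the first entrance into $B$ after this visit. That part is then an initial segment of $L_j$. The maximal subpath of $L_j$ in $B'$ containing $u$ has diameter at least $s/2$. From time $t_j$ on, the chain comes within $\varepsilon$ of this subpath, namely at $v$, and never hits it.

For each $j$ and each subpath, apply Lemma \ref{L:hit} at the first such approach. For any $J$ and $\delta$, if $\varepsilon$ is small and $n$ is large, the probability of a quasi-loop in $B$ is at most $\P(t_J<\infty)+J^2\delta$. This proves \eqref{eq:quasi}.

Cut $\gamma_n$ successively into minimal pieces of diameter larger than $r$. If there is no quasi-loop, the cut points are $\varepsilon$-separated, so their number is bounded. This is the tightness criterion of \cite{AB}. By \eqref{eq:quasi} every limit is simple. By the observation following \eqref{eq:quasi}, it meets $\partial D$ only in its endpoint.
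\qed

\subsection{Convergence of the Poisson kernel}
For a self-avoiding path $\eta$ of edges, let $H_\eta(v)$ be the probability that the chain from $v$ hits $\eta$, and does so first at the tip.

\begin{lemma}\label{L:kernel}
Let self-avoiding paths $\eta_n$ converge to a slit $\eta$ with tip $p$. Let $z,w\in D':=D\setminus\eta$, let $w_n\to w$, and assume $H_{\eta_n}(z_n)>0$. If $g:D'\to\D$ is conformal with $g(z)=0$ and $g(p)=\lambda$, then
\[
\frac{H_{\eta_n}(w_n)}{H_{\eta_n}(z_n)}\longrightarrow\re\frac{\lambda+g(w)}{\lambda-g(w)} .
\]
\end{lemma}
{\sc Proof.}
Write $H=H_{\eta_n}$ and $f_n=H/H(z_n)$. If $H(v)>0$, there is a path $\alpha_v$ from $v$ to the tip of $\eta_n$ on which $H\ge H(v)$. Otherwise the bounded martingale $H$ would almost surely drop below its initial value. This path meets $\eta_n$ only at the tip. By optional stopping,
\begin{align}\label{eq:Harnack}
H(v')\ge H(v)\,\P_{v'}(\text{the chain hits $\alpha_v$ before $\eta_n$}).
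\end{align}
By Lemma \ref{L:hit}, the probability is close to one if $v$ and $v'$ are close to each other in a compact subset of $D'$. So the $f_n$ are locally bounded and asymptotically equicontinuous in $D'$. Along a subsequence they converge locally uniformly to some $f\ge0$ with $f(z)=1$. By (A3), $f$ has the mean value property.

Next we show that for every small $r>0$,
\begin{align}\label{eq:bounded}
\limsup_{n\to\infty}\ \max_{v\notin B(p,2r)}f_n(v)<\infty .
\end{align}
By the Schoenflies theorem there is a Jordan curve $J\subset B(p,r)\subset D$ around $p$ which meets $\eta$ in a single point $q$. A point $o\in J\setminus\{q\}$ splits $J$ into two arcs $J^\pm$ from $o$ to $q$. Start the chain at $o_n\to o$, and fix a small $\delta>0$. Let $\mathcal A^\pm$ be the set of trajectories which, stopped on $\eta_n$, end there and are $\delta$-close to $J^\pm$. Both sets have probability at least some $c>0$ for large $n$. Indeed, by the support theorem the chain can follow $J^\pm$ until it is very close to $q$, and then Lemma \ref{L:hit} applies.

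Take one trajectory from each set and join their ends along $\eta_n$. As $\eta$ is simple, the connecting piece is small. For small $\delta$ we obtain a closed path in $B(p,2r)$ which avoids the tip of $\eta_n$ and winds around it. If $v\notin B(p,2r)$ and $H(v)>0$, then $\alpha_v$ meets this closed path, necessarily in a state outside $\eta_n$. Hence either all trajectories in $\mathcal A^+$ or all trajectories in $\mathcal A^-$ hit $\alpha_v$ before $\eta_n$. By \eqref{eq:Harnack}, $f_n(v)\le f_n(o_n)/c$, which proves \eqref{eq:bounded}.

By \eqref{eq:bounded} and (A3) for $D'$, the function $f$ tends to zero at every point of $\partial D'\setminus\{p\}$. Thus $f\circ g^{-1}$ is a positive harmonic function on $\D$ which vanishes on $\partial\D\setminus\{\lambda\}$ and equals one at the origin. By the Herglotz representation it is the Poisson kernel at $\lambda$.
\qed

\subsection{Identification of the limit}
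{\sc Proof of Proposition \ref{P:LERW}.}
By Lemma \ref{L:tight} we may assume that $\gamma_n$ converges almost surely to a slit $\gamma$. We need a clock which makes sense both for $\gamma_n$ and for $\gamma$. For a curve $\eta$ starting at $\eta_0$ let
\[
\Theta(\eta)=\frac1{\dist(z,\eta)}-\frac1{|z-\eta_0|}+\int_D\big(|x-\eta_0|-\dist(x,\eta)\big)dx .
\]
This functional is continuous on curves avoiding $z$, and it increases strictly from $0$ to $\infty$ along $\gamma$. We parametrize $\gamma$ by it and write $\gamma^t=\gamma[0,t]$. Let $\gamma_n^t$ be $\gamma_n$ stopped at the first state where $\Theta\ge t$. Then $\gamma_n^t\to\gamma^t$.

Fix $T>0$. We restrict to branches with $|\eta_0-z|\ge\frac12\dist(z,\partial D)$, an event whose probability tends to one. Up to time $T$ they avoid a fixed disc around $z$. Wilson's algorithm, started at the tip of $\eta$, gives for $v\notin\eta$
\[
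\P(\text{the branch of $v$ begins with $\eta$})=\P(\eta\text{ is the branch of its tip})\,H_\eta(v).
\]
Let $w_n\to w$, with $w$ close to $z$. By \eqref{eq:Harnack} and Lemma \ref{L:hit}, $H_\eta(w_n)\le2H_\eta(z_n)$ for all $\eta$ avoiding the disc and all large $n$. So for $0<s\le t\le T$ and bounded continuous $\Phi$, the branch $\tilde\gamma_n$ of $w_n$ satisfies, with the above restriction on both sides,
\[
\E\big[\Phi(\tilde\gamma_n^s)\big]=\E\Big[\Phi(\gamma_n^s)\frac{H_{\gamma_n^t}(w_n)}{H_{\gamma_n^t}(z_n)}\Big].
\]
The left-hand side does not depend on $t$. By Lemma \ref{L:kernel} and bounded convergence,
\[
\re\frac{e^{iW_t}+g_t(w)}{e^{iW_t}-g_t(w)},\qquad0<t\le T,
\]
is a martingale of mean one in the filtration of $\gamma$.

Letting $t\to0$ and expanding in $g_0(w)$ gives $\E[e^{ijW_0}]=0$ for all $j\ge1$, so $e^{iW_0}$ is uniform. The martingales are bounded and harmonic in $w$, so we may differentiate at $w=z$. This shows that $N_t=\exp(\tau(t)-iW_t)$ is a continuous martingale. In particular $W$ is a semimartingale, and by It\^o's formula
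\[
\frac{dN}N=d\tau-\tfrac12\,d\langle W\rangle-i\,dW .
\]
Taking real and imaginary parts, we see that $W$ is a local martingale with $\langle W\rangle=2\tau$. By the Dambis--Dubins--Schwarz theorem, $\gamma$ has the law $\SLE_2(D,z)$.

For several points we use Wilson's algorithm and induction. By Lemma \ref{L:hit}, the chains killed on the earlier branches approximate the slit domain, so the next piece converges to $\SLE_2$ in that domain. The rest of its branch is part of an earlier one. This part converges as well, because the earlier limit curves are simple and each of their points has a unique path to $\partial D$.
\qed

\section{Proof of Theorems \ref{T:wired} and \ref{T:free}}\label{S:main}
We return to the random sites $X_1,\dots,X_n$ and use the certificate of Proposition \ref{P:law}, with $m=n$ in the wired case. In that case $\psi_x\ge-c_\partial(x)$, with equality on $S$, and therefore
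\begin{align}\label{eq:tight}
(w,w)\text{ is tight for }w\in\Lambda^c,\qquad(p(x),x)\text{ is tight for }x\in S .
\end{align}
The only estimate on the matching that we need is the following crude one.

\begin{lemma}\label{L:mesh}
Let $h_n=n^{-1/20}$. With probability tending to one, $|y-\xi|\le h_n$ for all tight pairs in the wired case. In the free case with convex $\Lambda$, the same holds for all tight pairs with $y\in\overline\Lambda$.
\end{lemma}
{\sc Proof.}
Match $X$ with $\{Y_1,\dots,Y_n\}$ as far as possible within the squares of a grid of side $n^{-1/6}$, and match the rest arbitrarily. The expected number of remaining points is $\lesssim n^{2/3}$, and so is the expected cost. Hence, with probability tending to one, the optimal cost is at most $n^{3/4}$ for both problems.

In the optimal matching every $Y_j$ forms a tight pair with its partner, or with $p(Y_j)$ if it is unmatched. In the free case this is Lemma \ref{L:path} with $z=Y_n$. By Chernoff's bound we may also assume that every disc of radius $r\ge n^{-1/4}$ in $\Lambda$ contains $\gtrsim nr^2$ of the points $Y_j$.

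Suppose that a tight pair as in the statement has length $\ell>h_n$ and midpoint $o$. By \eqref{eq:mono}, no tight pair has both entries in $B(o,\ell/4)$. The set $B(o,\ell/8)\cap\Lambda$ contains a disc of radius $\gtrsim\ell$. This follows from \eqref{eq:tight} in the wired case and from convexity in the free case. So $\gtrsim n\ell^2$ points travel a distance at least $\ell/8$. The cost is then $\gtrsim n\ell^4\ge n^{4/5}$, which is impossible for large $n$.
\qed
\medskip

We now condition on $(X,S,\psi)$. It suffices to prove convergence along every deterministic sequence of such data which satisfies the bound of Lemma \ref{L:mesh} and the almost sure properties established above.

\subsection{The wired problem}
{\sc Proof of Theorem \ref{T:wired}.}
The cells $V_x$ for $x\in U=X\setminus S$, with the maps $\xi_x$ of Subsection \ref{SS:cells}, form an orthogonal network of mesh $h_n$. Its rates are the conductances \eqref{eq:kappa}. We check that the walks approximate $\Lambda$.

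Consider an edge $[x,x']$ between two states. By regularity there is a point $y$ which is tight with $x$ and $x'$ and with nothing else. Let $\mu$ be a probability measure on $\{x,x'\}$. Let $\mu'$ be a finitely supported probability measure with the same barycentre, whose atoms are all tight with a common point $y'$. Tightness with $y$ means minimizing $\Psi(\xi)-2y\cdot\xi$, where $\Psi(\xi)=|\xi|^2+\psi_\xi$. So $\int\Psi\,d\mu\le\int\Psi\,d\mu'$, and using $y'$ we get the reverse inequality. Hence all atoms of $\mu'$ are tight with $y$, and they belong to $\{x,x'\}$.

Taking $\mu'$ on the endpoints of another edge gives (A1). Taking $\mu'=\delta_w$ and using \eqref{eq:tight} shows that all edges lie in $\Lambda$.

By \eqref{eq:tight}, the set $S$ lies within $h_n$ of $\partial\Lambda$. Thus every point of $\Lambda$ at distance more than $2h_n$ from $\partial\Lambda$ is within $h_n$ of $U$, which gives (A2).

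For (A3), use Proposition \ref{P:BM} to couple the extended walks so that they converge to Brownian motion. The walk is killed only near $\partial\Lambda$, so in the limit it is not killed before the Brownian exit time. By \eqref{eq:loop}, shortly after that time the extended walk winds around a point of $\partial\Lambda$. Since $\Lambda$ is simply connected and contains all edges, the walk has been killed by then. This proves (A3).

By Proposition \ref{P:law}, $\pi$ is the random forest of this walk. By Lemma \ref{L:path}, $\gamma_n^z$ is within $O(h_n)$ of the branch of the site whose cell contains $z$. Proposition \ref{P:LERW} finishes the proof.
\qed

\subsection{The free problem}
Now $\Lambda$ is convex, and the sets $V_x\cap\Lambda$ are convex with nonempty interior. Let $U^*$ be the set of corners of the diagram inside $\Lambda$. The segments $V_x\cap V_{x'}\cap\Lambda$ of positive length are the edges of a planar graph on $U^*$ and one further vertex $\partial\Lambda$. Its dual is the adjacency graph of the cells.

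By planar duality \cite{LP}, the segments which carry no point $Y_j$ form a spanning tree $\mathcal T^*$ of this graph. By \eqref{eq:ust}, its law is proportional to the product of the weights
\begin{align}\label{eq:dualrate}
\frac1{\kappa(x,x')}=\frac{|x-x'|}{\Ha^1(V_x\cap V_{x'}\cap\Lambda)} .
\end{align}

These weights again come from an orthogonal network. For $v\in U^*$ let $V_v^*$ be the convex hull of the sites which are tight with $v$. These are faces of the weighted Delaunay subdivision. Each side $[x,x']$ of $V_v^*$ corresponds to an edge $V_x\cap V_{x'}$ which leaves $v$ in the direction of the outer normal. On this side we let $\xi_v$ be the other endpoint of $V_x\cap V_{x'}\cap\overline\Lambda$.

Then (N1) is clear, while (N2) and (N3) follow from \eqref{eq:mono} and Lemma \ref{L:mesh} by taking convex combinations. The rates are \eqref{eq:dualrate}. The edges are part of the diagram and lie in $\Lambda$, and the walk is killed exactly on $\partial\Lambda$. As in the wired case, these walks approximate $\Lambda$.

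Let $(z_k)$ be dense in $\Lambda\setminus\{a,b\}$. Let $\beta_k^n$ be the branch of $\mathcal T^*$ from $\partial\Lambda$ to a corner closest to $z_k$. By Proposition \ref{P:LERW},
\begin{align}\label{eq:dualconv}
(\beta_k^n)_{k\ge1}\longrightarrow(\beta_k)_{k\ge1}\quad\text{in law.}
\end{align}
Put $F_k^n=\partial\Lambda\cup\beta_1^n\cup\dots\cup\beta_k^n$. Let $\Delta_k^n$ be the largest diameter of the path in $\mathcal T^*$ from a corner to $F_k^n$. The next lemma and its proof follow Schramm's finiteness theorem \cite{Sch}.

\begin{lemma}\label{L:finite}
For every $\delta>0$, $\lim_{k\to\infty}\limsup_{n\to\infty}\P(\Delta_k^n>\delta)=0$.
\end{lemma}
{\sc Proof.}
Let $J$ be maximal with $2^{-J}\ge Kh_n$, and fix $j_0$. For large $k$ and then large $n$, every corner is within $2^{-j_0}$ of $G_{j_0}:=F_k^n$. For $j_0<j\le J$ choose a $2^{-j}$-dense set $P_j\subset U^*$ with $|P_j|\lesssim4^j$. Let $P_{J+1}=U^*$, which has at most $n^3\lesssim2^{60J}$ elements. Let $G_j$ be the union of $G_{j-1}$ and the branches of $P_j$.

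Given $G_j$, the path from a corner to $G_j$ is the loop-erasure of the walk stopped on $G_j$. The set $G_j\cup\Lambda^c$ is connected, unbounded, and comes within $2^{-j}$ of every corner. By Corollary \ref{C:circle}, from any corner the walk is stopped within distance $4\cdot2^{-j}$ with probability at least $c$. It therefore travels farther than $5j^22^{-j}$ with probability at most $(1-c)^{j^2}$.

Take a union bound over $P_{j+1}$ and over $j_0\le j\le J$. Outside an event of probability $\lesssim\sum_{j\ge j_0}2^{60j}(1-c)^{j^2}$, we get $\Delta_k^n\le\sum_{j\ge j_0}10j^22^{-j}$. Both sums tend to zero as $j_0\to\infty$.
\qed
\medskip

{\sc Proof of Theorem \ref{T:free}.}
Let $\alpha_n$ be the polygon from $a$ to $b$ through the points $Y_j$ on $\gamma_n^{a,b}$. By Theorem \ref{T:exact} it runs through distinct cells and passes from one to the next through the relative interior of a side. So it is a simple arc in $\Lambda$ which avoids $\mathcal T^*$. It is within $O(h_n)$ of $\gamma_n^{a,b}$.

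Let $\theta_n$ be the continuous determination of the argument in \eqref{eq:theta} on $\mathbb C\setminus\alpha_n$ which vanishes at infinity. It is the principal value on $\partial\Lambda$, it is continuous along the branches of $\mathcal T^*$, and it jumps by $2\pi$ across $\alpha_n$.

Pass to a subsequence and to a coupling in which, almost surely, the convergence \eqref{eq:dualconv} holds, $\Delta_k^n\to\Delta_k$ for each $k$, and $\alpha_n$ converges to a compact set $A$ in the Hausdorff distance. By Lemma \ref{L:finite}, $\Delta_k\downarrow0$ almost surely. Since $\beta_k$ avoids $a$ and $b$, the values of $\theta_n$ along $\beta_k^n$ converge uniformly to those of $\theta$ along $\beta_k$.

We show that $A=\Gamma_\Lambda^{a,b}$. Both sets contain $a$ and $b$. Let $x\in\overline\Lambda\setminus\{a,b\}$, and fix a continuous determination $\theta_0$ of the argument near $x$.

If $x\notin A$, a disc around $x$ is disjoint from $\alpha_n$ for large $n$. On this disc $\theta_n-\theta_0$ is constant, and hence so is $\theta-\theta_0$. Thus $x\notin\Gamma_\Lambda^{a,b}$.

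If $x\in A$, then $\alpha_n$ crosses an edge of the diagram at distance $o(1)$ from $x$. Follow $\mathcal T^*$ from both ends of this edge until $F_k^n$ is reached, at $u_n$ and $u_n'$. This gives a path from $u_n$ to $u_n'$ which stays within $\Delta_k+o(1)$ of $x$ and crosses $\alpha_n$ exactly once. For large $k$, the values of $\theta_n-\theta_0$ at $u_n$ and $u_n'$ therefore differ by $2\pi$. Letting $n\to\infty$, we find two points of $\partial\Lambda\cup\beta_1\cup\dots\cup\beta_k$ within $\Delta_k$ of $x$ at which $\theta-\theta_0$ differs by $2\pi$. As $\Delta_k\to0$, we get $x\in\Gamma_\Lambda^{a,b}$. This proves the convergence.

Finally, $\varphi$ extends to a homeomorphism of the closures. It maps $(\beta_k)$ to the branches of the wired tree in $\Lambda'$ with tips $\varphi(z_k)$. The function
\[
u\mapsto\frac{\varphi(u)-\varphi(a)}{u-a}\cdot\frac{u-b}{\varphi(u)-\varphi(b)}
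\]
is continuous and has no zeros on $\overline\Lambda$, so it has a continuous argument. Hence, if $\theta'$ denotes the function \eqref{eq:theta} for the image tree, $\theta'\circ\varphi-\theta$ extends continuously to $\overline\Lambda$. By \eqref{eq:Gamma}, $\varphi(\Gamma_\Lambda^{a,b})=\Gamma_{\Lambda'}^{\varphi(a),\varphi(b)}$ in this coupling.
\qed

\end{document}
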